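# Ramanujan graphs of every degree with girth $(1-\varepsilon)\log_{d-1}n$, in deterministic polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$, every $\varepsilon>0$ and every large $n$ with $dn$ even, we construct in deterministic polynomial time a non-bipartite $d$-regular Ramanujan graph on $n$ vertices with girth greater than $(1-\varepsilon)\log_{d-1}n$. This answers both open problems of Paredes (2020), with "near-Ramanujan" strengthened to "Ramanujan".

## 1. Introduction

For a $d$-regular graph $G$, let $\lambda(G)$ be the norm of its adjacency matrix on $\mathbf 1^\perp$. The graph is *Ramanujan* if $\lambda(G)\le2\sqrt{d-1}$.

**Theorem 1.** *For every $d\ge3$ and $\varepsilon>0$ there are $n_0$ and a deterministic algorithm that, given $n\ge n_0$ with $dn$ even, outputs a simple $d$-regular graph $G$ on exactly $n$ vertices with*
$$\operatorname{girth}(G)>(1-\varepsilon)\log_{d-1}n,\qquad \lambda(G)\le 2\sqrt{d-1}-n^{-1/2-\varepsilon}.$$
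*It uses $O_{d,\varepsilon}(n^{C})$ bit operations, where $C$ is an absolute constant.*

### Previous results

- **Near-Ramanujan graphs with large girth.** Paredes [Pa] starts from a graph that is bicycle-free at radius $r$, has at most $\tau$ cycles of length at most $r$, and has $\lambda\le\Lambda$, where $\Lambda\ge2\sqrt{d-1}$. If $r\le\frac23\log_{d-1}(n/\tau)-5$, he produces a slightly larger graph with girth at least $r$ and $\lambda\le\Lambda+O(1/r)$. This gives $\lambda\le2\sqrt{d-1}+\varepsilon$ with girth $c\log_{d-1}n$ for $c<1/4$ by a randomized algorithm. Using [MOP], it gives girth $\Omega(\sqrt{\log n})$ deterministically. He asks for logarithmic girth deterministically, and for $c=0.99$ with randomness.
- **Arithmetic graphs.** When $d-1$ is a prime power, [LPS, Ma, Mo] give Ramanujan graphs of special orders. Their girth bounds are $(\frac23-o(1))\log_{d-1}n$ in the non-bipartite case and $(\frac43-o(1))\log_{d-1}n$ in the bipartite case.
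- **Ramanujan graphs of every degree.** Bipartite ones exist by [MSS], and non-bipartite ones by [HMY]. A recent OpenAI preprint [OAI] constructs the latter deterministically for large even $n$, in time $n^{O_d(1)}$. These theorems assert no growing girth. (The pairing stage of [OAI] has a girth-exclusion parameter of about $2\cdot10^{-7}\log_{d-1}n$ and is followed by edge switches.) Margins of order $n^{-2/3}$ below $2\sqrt{d-1}$ follow from [HMY] and, for the second eigenvalue, from [CM].
- **Girth alone.** Erdős and Sachs [ES] reach $(1-o(1))\log_{d-1}n$. Linial and Simkin [LS] reach $(1-\varepsilon)\log_{d-1}n$ by a random greedy process.

### What is new

Theorem 1 strengthens each output guarantee of Paredes's theorem. There is no spectral loss, there are no extra vertices, and the girth constant is $1-\varepsilon$. The graph is built from scratch, so no input graph is needed. To my knowledge, for general $d$ even the existence of near-Ramanujan graphs with this girth was unknown. The construction is not strongly explicit, and it does not reach the constant $4/3$ of the bipartite arithmetic graphs.

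### Method

We pair half-edges one at a time and never close a short cycle, as in [LS]. Each pair is chosen by minimizing a potential [Ra]. The spectrum is followed through rank-two updates on the zero-sum vectors over the unpaired half-edges. Such updates, and a bias that helps both spectral edges, also appear in [OAI]. Lemma 2 is a form of the Ihara–Bass identity [Ba]. The proof uses no results from these papers, only standard matrix facts [HJ].

There are two main new ingredients.

1. The girth condition forbids up to $n^{1-\varepsilon}$ partners for each half-edge. A matrix martingale reweights the remaining pairs so that the weight matrix is within $n^{1/2-\Omega(\varepsilon)}$ of the all-ones matrix in operator norm.
2. We aim below the Ramanujan bound from the start. This creates an excess in one trace, which a small tilt of the weights removes when about $n^{3/4}$ half-edges remain.

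## 2. Setup

### 2.1 Parameters

We may assume that $\varepsilon\le1/10$ is rational. Put
$$q=d-1,\quad N=dn,\quad \delta=\varepsilon/100,\quad g=\lfloor(1-\varepsilon)\log_qn\rfloor,\quad \omega=N^{-1/4-2\delta},$$
$$R=N^{1/p},\qquad \Xi=N^{\delta/100},$$
where $p$ is a large even constant. Constants in $O(\cdot)$ and $\asymp$, and constants called $C$, may depend on $d,\varepsilon,p$. We always take $N$ large.

We write $A\lesssim B$ or $A=\tilde O(B)$ if $|A|=O(R^cB)$ with $c$ an *absolute* constant. This absorbs fixed powers of $\log N$. Only finitely many exponents $c$ occur, and we fix $p\ge8$ so large that $R^{c+1}\le\Xi^{1/2}$ for all of them. In particular, $\tilde O(1/\Xi)=O(1/R)$.

Each vertex has $d$ half-edges, called *stubs*. Let $S$ be the set of unpaired stubs, $\ell=|S|$ and $t=\ell/N$. A step pairs $a,b\in S$ and leaves $S'=S\setminus\{a,b\}$. Primes denote values after the step, and $\Delta Y=Y'-Y$. Angle brackets denote averages over $S$. We write $J$ for the all-ones matrix and $\circ$ for the entrywise product.

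Let $\ell_1,\ell_2,\ell_3$ be the least even integers that are at least $N^{3/4}$, $N^{1/2+2\delta}$, $N^{3\delta/2}$ respectively. Steps are taken while $\ell>\ell_3$. Define
$$h=\frac t{t+\omega},\quad L=1+\frac t{(t+\omega)^2},\quad \zeta=N^{-\delta}(1-h)^{3/2},\quad \xi=N^{\delta/4}\zeta,\quad \eta=\frac{N^{-\delta}(1-h)^2}L .$$
For $\ell\ge\ell_3$ we have
$$\ell\eta\asymp\min(N^{1/2-5\delta},N^{-\delta}\ell),\qquad \Xi^3/\ell\le\eta\le\zeta/L,\qquad \zeta^2/L\le N^{-\delta}\eta,\tag{1}$$
$$L^2/\ell=O(\xi^2),\qquad (h+\Xi^3\zeta)L^2/\ell=O(\zeta^2).\tag{2}$$
For (1), note that $\eta\asymp N^{-\delta}\omega^2/(t+\omega^2)$. For (2), note that $\zeta^2=N^{-3/4-8\delta}(t+\omega)^{-3}$ dominates both $(L-1)^2/\ell$ and $h/\ell$. Also $h\ge\frac12$ if $t\ge\omega$, while $\xi^2\asymp N^{-3\delta/2}$ if $t\le\omega$.

For a positive function $f(t)$, let $\operatorname{rate}(f)=-t\,\frac{d}{dt}\log f$. Then
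$$\operatorname{rate}(h)=h-1,\quad \operatorname{rate}(\zeta)=\tfrac32h,\quad h-1\le\operatorname{rate}(L)\le h,\quad \operatorname{rate}(\eta)\ge h.\tag{3}$$

### 2.2 The spectral state

Let $\mathcal H_S$ be the space of zero-sum vectors in $\mathbb R^S$, and let $P$ be the projection onto it. Operators on $\mathcal H_S$ are extended by zero on $\mathbf 1$. We identify a perfect matching $\sigma$ of $S$ with its permutation matrix. A symmetric operator $K$ on $\mathcal H_S$ is *compatible* with $\sigma$ if $\sigma-K$ and $\sigma$ have the same inertia on $\mathcal H_S$.

Choose positive rationals $s,\mu_0$ with $O(\log N)$ bits such that
$$qs^2=(1+\omega)^{-1}+O(1/N),\qquad \mu_0=\omega^2+O(1/N),$$
and put $u=s-\mu_0<1/\sqrt2$. Let $V$ be the stub–vertex incidence matrix. On the set of all stubs, define $K_0=P(sVV^T-uI)P$.

**Lemma 2.** *If $K_0$ and $-K_0$ are both compatible with $\sigma$, then the graph with adjacency matrix $A=V^T\sigma V$ has $\lambda(G)\le2\sqrt q-\omega^2/2$.*

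*Proof.* Put
$$z_0=du+\frac{1-u^2}s=qs+\frac1s-(q-1)\mu_0-\frac{\mu_0^2}s=2\sqrt q-\Big(q-1-\frac{\sqrt q}4+o(1)\Big)\omega^2 .$$
Then $z_0\le2\sqrt q-\omega^2/2$. Suppose that $Af=\lambda f$ for a unit vector $f\perp\mathbf1$, with $|\lambda|\ge z_0$. Let $y=Vf$ and $\tilde\sigma=\operatorname{sign}(\lambda)\sigma$. On the zero-sum vectors,
$$\tilde\sigma-K_0\preceq\tilde\sigma+u-syy^T,\qquad \frac{\det(\tilde\sigma+u-syy^T)}{\det(\tilde\sigma+u)}=1-s\,\frac{|\lambda|-du}{1-u^2}\le0 .$$
So $\tilde\sigma-K_0$ has fewer positive eigenvalues than $\tilde\sigma+u$, which has the inertia of $\tilde\sigma$. This contradicts compatibility. ∎

We maintain two operators $K_\pm$ on $\mathcal H_S$, initially $\pm K_0$. The letter $K$ stands for either one. When $a,b$ are paired, put
$$E=P[e_a,e_b](I_2-J_2/\ell)^{-1/2},\qquad \sigma_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad M=(\sigma_2-E^TKE)^{-1}.$$
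The columns of $E$ form an orthonormal basis of $\mathcal H_S\ominus\mathcal H_{S'}$, so $P'=P-EE^T$. Define
$$K'=P'(K+KEME^TK)P'.\tag{4}$$

**Lemma 3.** *Suppose that $\|E^TKE\|=o(1)$. If $K'$ is compatible with a matching $\sigma'$ of $S'$, then $K$ is compatible with $\sigma=\sigma'\cup\{ab\}$. Moreover, the inequalities $uP\pm K_\pm\succeq0$ are preserved.*

*Proof.* We have $\sigma E=E\sigma_2$. The block $\sigma_2-E^TKE$ of $\sigma-K$ has the inertia of $\sigma_2$, and its Schur complement is $\sigma'-K'$. Additivity of inertia gives the first claim.

For the second, let $B=uP\pm K_\pm\succeq0$. Since $P'E=0$,
$$uP'\pm K'_\pm=P'B^{1/2}\big(I\pm B^{1/2}EME^TB^{1/2}\big)B^{1/2}P'.$$
This is positive semidefinite because $\|M\|\,\|E^TBE\|\le u+o(1)<1$. ∎

Write $\tau(A)=\operatorname{tr}A/\ell$. For each sign, put
$$X=K^2,\quad \alpha_x=K_{xx},\quad \theta_x=X_{xx},\quad \mu=\tau(K),\quad \theta=\tau(K^2),\quad \kappa=\tau(K^3).$$
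Also put $\rho=\tau(K_+K_-)$ and $\chi=\tau(K_+^2K_-^2)\ge0$. The initial value $\kappa_0$ of $\kappa$ is $\pm(q-1)/\sqrt q+o(1)$, which is bounded away from zero.

The target value of $\theta$ is $h$. The other targets are
$$\bar\kappa=\frac{\kappa_0(1+\omega)^3h^3}t,\qquad \bar\rho=\frac{-t}{2+\omega-t},\qquad \bar\mu_\pm=\pm\mu_0\frac{1+\omega}{t+\omega}\min\{1,(\ell/\ell_1-1)_+\}.$$
They satisfy $\bar\kappa=O(hL)$, $\bar\rho=O(h)$ and $\bar\mu=O(\zeta/L)$.

### 2.3 The girth state

For distinct $x,y\in S$, let $\operatorname{dist}(x,y)$ be one plus the distance between their vertices in the current graph. Set $\operatorname{dist}(x,x)=\infty$. Pairing $a,b$ creates no cycle shorter than $\operatorname{dist}(a,b)$. For distinct $x,y\in S'$,
$$\operatorname{dist}'(x,y)=\min\{\operatorname{dist}(x,y),\ \operatorname{dist}(x,a)+\operatorname{dist}(b,y),\ \operatorname{dist}(x,b)+\operatorname{dist}(a,y)\}.\tag{5}$$

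Put $q_1=q^{1+\delta/2}$, $q_2=q^{1+\delta}$ and $\epsilon_j=q_2^{j/2}N^{-1/2-\delta}$. For $j\le g$,
$$\epsilon_j^2\le q_1^j/N\le q_2^g/N\le N^{-99\delta}.\tag{6}$$
Let $\pi_{xy}=q_1^{-\operatorname{dist}(x,y)}$. Let $z_k(x)$ be the $k$th elementary symmetric polynomial in $(\pi_{xy})_{y\in S}$, and put $Z_k=\langle z_k\rangle$.

While $\ell>\ell_2$, we also maintain symmetric matrices $F_1,\dots,F_g$ on $S$, with zero diagonal, such that
$$F_j(x,y)=1\quad\text{whenever }\operatorname{dist}(x,y)\le j.\tag{7}$$
Initially all their other entries are zero. Let $\bar F_j$ be $F_j$ with the entries in (7) replaced by zero, and let $F_0=0$. The update rule is given in §3.3.

## 3. The algorithm

### 3.1 The potential

Fix $c_0>0$ with $(1+c_0)q/q_1<1$. Let $\varphi(y)=y^2+y^p$ and $\psi=\exp(-C_0t^{2/p})$, where the constant $C_0$ is chosen in §4. The potential $\Phi$ is the sum of the ratios $Y/\bar Y$ in the table. Rows S1–S6 are included for both signs.

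| Row | Statistic $Y$ | Envelope $\bar Y$ | Range |
|---|---|---|---|
| G1 | $Z_1$ | $t/(t+c_0)$ | |
| G2 | $Z_k$ | $(\log N)^{(k-1)^2}t^k\psi$ | $2\le k\le p$ |
| G3 | $\sum_{j,x,y}(\bar F_j(x,y)/\epsilon_j)^p$ | $\psi$ | $\ell>\ell_2$ |
| G4 | $\sum_j\operatorname{tr}(q_2^{-j/2}F_j)^p$ | $N^2\psi$ | $\ell>\ell_2$ |
| S1 | $(\mu-\bar\mu)^2$ | $(\Xi\eta)^2$ | |
| S2 | $(\theta-h)^2$ | $(\Xi^3\zeta)^2$ | |
| S3 | $(\kappa-\bar\kappa)^2$ | $(\Xi^4\zeta L)^2$ | |
| S4 | $\operatorname{tr}K^p$ | $(R^4L)^p$ | |
| S5 | $\langle\varphi(R^3\alpha_x)\rangle$ | $(\Xi^2\zeta/L)^2$ | |
| S6 | $\langle\varphi((\theta_x-1)_+)\rangle$ | $N^\delta\zeta^2$ | |
| M1 | $(\rho-\bar\rho)^2$ | $(\Xi^3\zeta)^2$ | $\ell>\ell_1$ |
| M2 | $\chi$ | $\Xi^3(1/t+\zeta/t^2)$ | $\ell>\ell_1$ |

Initially $Z_1=q/q_1$, $\alpha_x=\pm\mu_0+O(1/N)$ and $\theta_x=(1+\omega)^{-1}+O(1/N)$. Also $\rho=-\theta$, and all of $Z_k,\|K\|,\|F_j\|$ are $O(1)$. Hence the initial potential is $(1+c_0)q/q_1+o(1)$, which is bounded away from $1$.

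Call a state *good* if $\Phi\le1$, (7) holds when $\ell>\ell_2$, and $uP\pm K_\pm\succeq0$. In a good state,
$$|\alpha_x|\le R^{-2},\qquad \theta_x\le2R,\qquad |K_{xy}|\le\tfrac34,\qquad \|K\|\le R^4L,\qquad \tau(|K|^3)=O(L),\tag{8}$$
$$\langle\alpha_x^2\rangle^{1/2}\le\Xi^2\zeta/L,\qquad \mu=O(\Xi\zeta/L),\qquad |\theta-h|\le\Xi^3\zeta,\qquad \theta L^2/\ell=O(\zeta^2).\tag{9}$$
The third and fifth bounds in (8) use $uP\pm K_\pm\succeq0$. The last bound in (9) uses (2).

Let $\deg_j(x)=\#\{y\in S:\operatorname{dist}(x,y)\le j\}$. Since $\binom{\deg_j(x)}pq_1^{-jp}\le\ell Z_p$, we have
$$\deg_j(x)=O(q^j),\qquad \deg_j(x)\lesssim1+tq_1^j,\qquad \langle\deg_j\rangle\le q_1^jZ_1=O(tq_1^j).\tag{10}$$

### 3.2 A distribution on pairs

Fix a good state with $\ell>\ell_3$. An ordered pair of distinct stubs $(a,b)$ is *admissible* if $\operatorname{dist}(a,b)>g$ and, for both signs,
$$|K_{ab}|\le R^{-3},\qquad |K_{xa}K_{xb}|\le R^{-3}\ \text{ for all }x.\tag{11}$$
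For such a pair $\|E^TKE\|=O(R^{-2})$, so Lemma 3 applies.

If $\ell>\ell_2$, let $w=J-I-F_g$. Otherwise let $w$ be the indicator matrix of the pairs $x\ne y$ with $\operatorname{dist}(x,y)>g$. In the *window* $\ell_1<\ell\le2\ell_1$, put
$$\gamma=\mu_0\frac{1+\omega}{t+\omega}\cdot\frac\ell{\ell_1},\qquad \Gamma=\gamma\ell^2\Big(\frac{X_+}{\operatorname{tr}X_+^2}-\frac{X_-}{\operatorname{tr}X_-^2}\Big).$$
Outside the window put $\gamma=0$ and $\Gamma=0$.

Obtain $W$ from $w\circ(J-\Gamma)$ by zeroing the inadmissible entries and rescaling so that the entries sum to $\ell^2$. From now on, $\mathbb E$ refers to choosing $(a,b)$ with probability $W_{ab}/\ell^2$, and $\|\cdot\|_2$ is the corresponding $L^2$ norm.

**Lemma 4.** *The matrix $W$ is symmetric, its entries lie in $[0,1+O(1/R)]$, and its row averages are $1+O(1/R)$. Moreover,*
$$\|W-J\|\lesssim\ell\zeta/L,\qquad \mathbb E(X_\pm)_{ab}=\mp\gamma+\tilde O(\eta).$$

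*Proof.* In the window, $L\asymp1/t\asymp N^{1/4}$, $\zeta\asymp N^{-4\delta}$ and $\gamma\asymp\zeta/L\asymp N^\delta\eta$. Rows S3 and M2 give
$$\operatorname{tr}X^2\ge\ell\kappa^2/\theta=\Omega(N^{5/4}),\qquad \operatorname{tr}X_+X_-=O(\Xi^3N^{5/4-4\delta}).$$
So the coefficients of $X_\pm$ in $\Gamma$ are $O(N^{-4\delta})$. Hence, inside or outside the window,
$$\Gamma_{xy}\lesssim N^{-4\delta},\qquad \|\Gamma\|\lesssim\ell\zeta/L,\qquad \operatorname{tr}(\Gamma X_\pm)/\ell^2=\pm\gamma+O(\eta).$$

By G4, $\|w-J\|\lesssim q_2^{g/2}$ if $\ell>\ell_2$. By (10), $\|w-J\|\lesssim1+tq_1^g$ otherwise. In both cases (1) and (6) give $\|w-J\|\lesssim\ell\eta$. Schur's inequality $\|A\circ X\|\le\|A\|\max_xX_{xx}$, valid for $X\succeq0$, then gives $\|(w-J)\circ\Gamma\|\lesssim\ell\eta$.

For each $a$, only $O(R^8)$ stubs $b$ violate (11), because $\sum_bK_{ab}^2\le2R$ and $\sum_{x,b}K_{xa}^2K_{xb}^2\le4R^2$. So before rescaling, the matrix is within $\tilde O(\ell\eta)$ of $J-\Gamma$ in norm. Since $\Gamma\mathbf1=0$, the rescaling factor is $1+\tilde O(\eta)$. Thus $\|W-J+\Gamma\|\lesssim\ell\eta$. This gives both displayed claims, since $X\mathbf1=0$, $X\succeq0$ and $\operatorname{tr}X=O(\ell)$.

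Finally, the admissible entries of $W$ are $1+\tilde O(N^{-\delta})$ by G3 and (6). Each row has $\tilde O(\ell N^{-\delta})$ other entries, by (10) and the count above. ∎

We often bound the expectation of a nonnegative quantity by twice its average over independent uniform $a,b$. Lemma 4 also gives
$$\mathbb Ef_1(a)f_2(b)=\langle f_1\rangle\langle f_2\rangle+\tilde O\big((\zeta/L)\langle f_1^2\rangle^{1/2}\langle f_2^2\rangle^{1/2}\big).\tag{12}$$

### 3.3 Updating $F_j$

Suppose that $\ell>\ell_2$, and let $r_j(x)=\sum_yF_j(x,y)^2$. By G3, $|\bar F_j(x,y)|\le\epsilon_j$. Hence $\deg_j\le r_j\le\deg_j+tq_1^j$, and (6) and (10) give
$$r_j(x)=O(q_1^j),\qquad \langle r_j\rangle=O(tq_1^j),\qquad \frac{r_i(x)r_k(y)}\ell\lesssim\frac1\ell+\frac{q_1^j}N\lesssim N^{-\delta}\epsilon_j\quad(i+k\le j).\tag{13}$$
For each $j$ define
$$U(x,y)=\sum_{i=1}^{j-1}(F_i-F_{i-1})(x,a)\,F_{j-i}(y,b),\qquad H=(J-U)\circ(J-U^T).$$
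By (13), $\mathbb EU(x,y)^2\lesssim N^{-\delta}/\ell$. Therefore
$$\mathbb EH(x,y)=1+\tilde O\big((N^{-\delta}/\ell)^{1/2}\big).\tag{14}$$
With entrywise division, put
$$D_j=(J-I-F_j)\circ(J-H/\mathbb EH),\qquad F_j'=(F_j+D_j)|_{S'\times S'}.$$
Then $\mathbb ED_j=0$.

This rule preserves (7). Entries equal to $1$ do not change. If $\operatorname{dist}(x,a)=i_0$ and $\operatorname{dist}(y,b)\le j-i_0$, then the terms of $U(x,y)$ with $i>i_0$ vanish, and the others telescope to $F_{i_0}(x,a)=1$. So $H(x,y)=H(y,x)=0$ and $F_j'(x,y)=1$. By (5), this covers all new cases of (7).

### 3.4 Proof of Theorem 1

Sections 4–6 prove the following estimate.

**Proposition 5.** *In every good state with $\ell>\ell_3$, we have $\mathbb E\Phi'\le\Phi+O\big(1/(\ell\log^2N)\big)$.*

While $\ell>\ell_3$, the algorithm chooses an admissible pair that minimizes $\Phi'$ to within $N^{-2}$. The total increase of $\Phi$ is $O(1/\log N)$. By induction, every state is good and no cycle of length at most $g$ is created.

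**The last stubs.** Now let $\ell=\ell_3$. By G1 and (6), $\sum_{x,y}\pi_{xy}=O(\ell^2/N)<q_1^{-g}$. So any two remaining stubs have $\operatorname{dist}>g$, and every perfect matching $\sigma$ of $S$ completes the graph with girth greater than $g$.

Choose $\sigma$ uniformly. We have $\|K\sigma K\|_F^2=\sum_{x,y}X_{xy}X_{\sigma x,\sigma y}$. Since $X\mathbf1=0$, for $x\neq y$ the mean of $X_{\sigma x,\sigma y}$ is
$$\frac{X_{xy}}{\ell-1}+\frac{2X_{xx}+2X_{yy}+2X_{xy}-\operatorname{tr}X}{(\ell-1)(\ell-3)}.$$
For $x=y$ the mean is at most $\operatorname{tr}X/(\ell-1)$. Using $\sum_{y\ne x}X_{xy}=-X_{xx}$ and $\|X\|_F\le\operatorname{tr}X$, the mean of $\|K\sigma K\|_F^2$ is
$$O\big((\operatorname{tr}X)^2/\ell\big)=O(\ell\theta^2)=O(\Xi^6N^{-\delta/2})=o(1).$$
The quantity $\sum_\pm\|K_\pm\sigma K_\pm\|_F^2$ is quadratic in the entries of $\sigma$. So the method of conditional expectations finds $\sigma$ for which it is less than $1$.

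For this $\sigma$, the spectral radius of $\sigma K_\pm$ is less than $1$. Thus $\sigma-cK_\pm$ is invertible for all $c\in[0,1]$, and both $K_\pm$ are compatible with $\sigma$. Lemmas 3 and 2 give
$$\lambda(G)\le2\sqrt q-\omega^2/2\le2\sqrt q-n^{-1/2-\varepsilon}.$$

**Running time.** An iterated Schur complement is a single Schur complement. So $K_\pm$ can be computed directly from $K_0$ and the partial matching by rational linear algebra, and its entries have polynomial bit length. Admissibility is decided exactly.

Compute and store the entries of $\bar F_j$ symmetrically to within $2^{-N}$. This changes $\Phi$ by less than $N^{-2}$ per step, which is harmless. The weights and envelopes are needed only to polynomially many bits. There are at most $N$ steps, each with at most $N^2$ candidates. The constants $d,\varepsilon,p$ do not affect the exponent of the running time. ∎

### 3.5 How Proposition 5 is checked

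Define the drift $\mathcal DY=\frac\ell2\mathbb E\Delta Y$. Every envelope satisfies $\bar Y'/\bar Y=1+2\operatorname{rate}(\bar Y)/\ell+O(\ell^{-2})$. So it suffices to show, for each row,
$$\mathcal DY\le\operatorname{rate}(\bar Y)\,Y+O(\bar Y/\log^2N).\tag{15}$$
If $Y=y^2$ and $\bar Y=\bar y^2$, then (15) follows from
$$\mathcal Dy=cy+O(\bar y/R)\ \text{ with }c\le\operatorname{rate}(\bar y),\qquad \ell\,\mathbb E(\Delta y)^2=O(\bar y^2/R).\tag{16}$$
For averages we use the identity
$$\Delta Y=\frac{\Delta(\ell Y)+2Y}{\ell-2}.\tag{17}$$

## 4. The girth rows

In this section the constants $C$ do not depend on $C_0$, because our bounds for good states use only $\psi\le1$. Since $\operatorname{rate}(\psi)=(2C_0/p)t^{2/p}$, a large $C_0$ absorbs every drift term of the form $Ct^{2/p}Y$ or $CtY$.

### Rows G1 and G2

Fix $x\in S'$ and suppose that $\operatorname{dist}(x,a)\le\operatorname{dist}(x,b)$. By the triangle inequality, the third term in (5) can be omitted. So $\pi'_{xy}\le\pi_{xy}+\pi_{xa}\pi_{by}$ for all $y$. Consequently $z_k'(x)$ is at most the sum of the old monomials avoiding $a,b$, plus
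$$\sum_{i=1}^k\pi_{xa}\,z_{k-i}^{(a)}(x)\,z_i(b),$$
where the superscript means that the variable $\pi_{xa}$ is omitted. The other case is symmetric.

We have $\sum_a\pi_{xa}z^{(a)}_{k-i}(x)=(k-i+1)z_{k-i+1}(x)$. By Lemma 4, a given set of $k+1$ stubs meets $\{a,b\}$ with probability $(2(k+1)+O(1/R))/\ell$. Hence (17) gives
$$\mathcal DZ_k\le-(k-O(1/R))Z_k+(1+O(1/R))\sum_{i=1}^k(k-i+1)Z_iZ_{k-i+1}.$$
For $k=1$ this is (15), since $\operatorname{rate}(\bar Z_1)=\bar Z_1-1$. For $k\ge2$, the terms $i=1$ and $i=k$ contribute at most $CtZ_k$. The other terms are $O(\bar Z_k/\log^2N)$, since $(i-1)^2+(k-i)^2\le(k-1)^2-2$. This proves (15).

### Row G3

Below, $\sum_{(i,k)}$ runs over $i,k\ge1$ with $i+k\in\{j-1,j\}$. Over this range, $U$ is a signed sum of the matrices $T_{ik}=F_ie_ae_b^TF_k$.

Put $f_j=\bar F_j/\epsilon_j$. Fix $x\ne y$ with $\operatorname{dist}(x,y)>j$. Let $\mathcal N$ be the event that the second or third term in (5) is at most $j$. By (13), $\Pr\mathcal N\lesssim N^{-\delta}\epsilon_j/\ell$.

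Let $\nu=1_{\mathcal N^c}D_j(x,y)/\epsilon_j$. If the entry survives the step, then $f_j'(x,y)$ is either $0$ or $f_j(x,y)+\nu$. Since $\mathbb ED_j=0$ and $|D_j(x,y)|\le2$ on $\mathcal N$, we have $\mathbb E\nu\lesssim N^{-\delta}/\ell$.

Off $\mathcal N$, every product in $U(x,y)$ or $U(y,x)$ has a factor that is an entry of some $\bar F_i$. So $|U(x,y)|+|U(y,x)|\le\tilde U$ there, where
$$\tilde U=\sum_{(i,k)}\big(|\bar F_i(x,a)F_k(y,b)|+|\bar F_i(x,b)F_k(y,a)|\big)+(x\leftrightarrow y)=o(1).$$
It follows that $\epsilon_j|\nu|\le C(\tilde U+\mathbb E\tilde U+\Pr\mathcal N)$. We have $\epsilon_i/\epsilon_j\le q_2^{-k/2}$, and the entries of $F_k$ are at most $1$ in absolute value. Hölder's inequality with weights $k^{-2}$ gives, for $m\in\{2,p\}$,
$$\mathbb E\nu^m\le\frac C\ell\sum_{(i,k)}k^{2p}q_2^{-k}\Big(r_k(y)\langle f_i(x,\cdot)^m\rangle+(x\leftrightarrow y)\Big)+C\ell^{-m}.$$

Let $Y_j=\sum_{x,y}f_j(x,y)^p$. By (13), $\langle r_k^{p/m}\rangle^{m/p}\le Cq_1^kt^{2/p}$. Hölder's and Jensen's inequalities therefore give
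$$\sum_{x,y}f_j(x,y)^{p-m}\,r_k(y)\langle f_i(x,\cdot)^m\rangle\le Cq_1^kt^{2/p}(Y_i+Y_j).$$
Now sum the inequality $(f+\nu)^p\le f^p+pf^{p-1}\nu+C(f^{p-2}\nu^2+\nu^p)$ over $j,x,y$. The series $\sum_kk^{2p}(q_1/q_2)^k$ converges. Also $\sum_{j,x,y}|f_j(x,y)|^{p-m}\le(gN^2)^{m/p}\lesssim1$ for $m=1,2$. We obtain $\mathcal DY\le Ct^{2/p}Y+O(1/R)$, which proves (15).

### Row G4

If $A$ is symmetric and $D$ is a random symmetric matrix with mean zero, then
$$\mathbb E\operatorname{tr}(A+D)^p\le\operatorname{tr}A^p+2^p\big(\operatorname{tr}(A^{p-2}\,\mathbb ED^2)+\mathbb E\|D\|_F^p\big).\tag{18}$$
To see this, work in an eigenbasis of $A$, with eigenvalues $\lambda_i$. Let $\tilde D$ be the entrywise absolute value of $D$. By the weighted AM–GM inequality, a word with $k\ge2$ factors $D$ has trace at most
$$\sum_i|\lambda_i|^{p-k}(\tilde D^k)_{ii}\le\sum_i|\lambda_i|^{p-k}\|D\|_F^{k-2}(D^2)_{ii}\le\operatorname{tr}(A^{p-2}D^2)+\|D\|_F^p .$$
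Words with one factor $D$ have mean zero. This proves (18).

Write $w_j=J-I-F_j$. Then $D_j=B-\mathbb EB$, where $B=B_1+B_2+B_3+B_4$ and
$$B_1=U+U^T,\qquad B_2=-(I+F_j)\circ B_1,$$
$$B_3=(w_j/\mathbb EH-w_j)\circ B_1,\qquad B_4=-(w_j/\mathbb EH)\circ U\circ U^T.$$
By (13), $\|U\|_F\le Cgq_1^{j/2}$, and the entries of $U$ are $O(g)$. So $\|D_j\|_F\le Cg^2q_1^{j/2}$. Also $\mathbb ED_j^2\preceq4\sum_m\mathbb EB_m^2$. We bound the four terms.

**The term $B_1$.** Weighted Cauchy–Schwarz gives $UU^T\preceq C\sum_{(i,k)}k^2T_{ik}T_{ik}^T$, and similarly for $U^TU$ with weights $i^2$. By (13),
$$\mathbb EB_1^2\preceq\frac{Ct}\ell\sum_{(i,k)}k^2q_1^kF_i^2 .$$

**The term $B_2$.** Let $A=(I+F_j)\circ T_{ik}=\operatorname{diag}(F_ie_a)(I+F_j)\operatorname{diag}(F_ke_b)$. Average first over the inner diagonal factor and then over the outer one. Both $\mathbb EAA^T$ and $\mathbb EA^TA$ have norm at most
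$$2\|I+F_j\|^2\max_{x,y}r_i(x)r_k(y)/\ell^2 .$$
By G4 and (13), $\|\mathbb EB_2^2\|\lesssim N^{-\delta}q_2^j/\ell$.

**The term $B_3$.** By (14), $\|B_3\|_F^2\lesssim N^{-\delta}q_1^j/\ell$.

**The term $B_4$.** Up to a factor $O(g^4)$, $\mathbb E\|B_4\|_F^2$ is at most the largest of the sums
$$\frac1{\ell^2}\sum_{\substack{x\ne y\\ \operatorname{dist}(x,y)>j}}\Big[\sum_aF_i(x,a)^2F_{i'}(y,a)^2\Big]\Big[\sum_bF_k(y,b)^2F_{k'}(x,b)^2\Big]$$
with $i+k\le j$ and $i'+k'\le j$. By symmetry we may assume $i+i'\le j$. Then no $a$ has both $\operatorname{dist}(x,a)\le i$ and $\operatorname{dist}(y,a)\le i'$. So the first bracket is at most $\epsilon_i^2r_{i'}(y)+\epsilon_{i'}^2r_i(x)=O(q_1^{i+i'}/N)$. The second bracket sums over $x,y$ to $O(\ell q_1^{k+k'})$. By (6), $\mathbb E\|B_4\|_F^2\lesssim N^{-\delta}q_1^j/\ell$.

With $\hat F_j=q_2^{-j/2}F_j$, these four bounds give
$$q_2^{-j}\,\mathbb ED_j^2\preceq\frac{Ct}\ell\sum_{(i,k)}k^2(q_1/q_2)^k\hat F_i^2+\frac I\ell .$$
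Apply (18). Passing to a principal submatrix does not increase the trace of an even power. Also $\operatorname{tr}\hat F_j^{p-2}\hat F_i^2\le\operatorname{tr}\hat F_j^p+\operatorname{tr}\hat F_i^p$. Hence
$$\mathcal DY\le CtY+C(gN)^{2/p}Y^{1-2/p}+CNg^{2p+1}\le CtY+O(N^2/R),$$
which proves (15).

## 5. The trace rows

For the sign under consideration, put
$$\beta=|K_{ab}|+|\alpha_a\alpha_b|+1/\ell,\qquad \beta_1=\beta+|\alpha_b|,\qquad \beta_2=\beta+|\alpha_a|.$$
On admissible pairs, $\beta=O(R^{-3})$ and $\beta_1,\beta_2=O(R^{-2})$. Inverting the $2\times2$ matrix gives
$$M_{11}=\alpha_b(1+O(\beta))+O(1/\ell),\quad M_{22}=\alpha_a(1+O(\beta))+O(1/\ell),\quad M_{12}=1+O(\beta).\tag{19}$$
By (1), (2), (8) and (9),
$$\|\beta\|_2=O(\zeta/L),\qquad \|\beta_1\|_2=O(\Xi^2\zeta/L),\qquad \max_a\frac1\ell\sum_b\beta_1^2\lesssim(\xi/L)^2.\tag{20}$$
The same bounds hold for $\beta_2$ with $a$ and $b$ exchanged.

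### 5.1 Expansion by cuts

Let $\mathbf w=A_1\cdots A_j$ be a word in $K_+,K_-$, and let $M_i$ be the matrix $M$ belonging to $A_i$. By (4),
$$\operatorname{tr}\mathbf w'=\operatorname{tr}\prod_{i=1}^j(A_i+A_iEM_iE^TA_i)(I-EE^T).$$
Expand the product. Call a choice of $A_iEM_iE^TA_i$ a *letter cut*, and a choice of $-EE^T$ a *gap cut*. Then $\Delta\operatorname{tr}\mathbf w$ is the sum of the terms with at least one cut.

A term with $i$ letter cuts and $k$ gap cuts is $(-1)^k$ times the trace of a product of $i$ matrices $M$ and $i+k$ *blocks* $E^T\mathbf vE$. Here $\mathbf v$ runs over the cyclic subwords between consecutive cuts, and a cut letter appears on both sides of its cut. Up to a relative error $O(1/\ell)$ in norm, a block is the $\{a,b\}$ principal submatrix of $\mathbf v$.

Call a block *short* if $|\mathbf v|=1$, and *long* otherwise. Short blocks occur only when $k\ge1$. The lengths of the blocks sum to $j+i$. So if there are $r$ long blocks, then
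$$\sum_{\text{long}}(|\mathbf v|-2)=j-r-k.\tag{21}$$
Every term other than a single letter cut has $r=0$ or $r+k\ge2$.

For $2\le|\mathbf v|\le5$, (8) and (9) give
$$\mathbf v_{xy}\lesssim L^{|\mathbf v|-2},\qquad \mathbf v_{xx}\lesssim L^{|\mathbf v|-2}\max_\pm\theta_x,\qquad \|\mathbf v_{ab}\|_2\lesssim\zeta L^{|\mathbf v|-2}.\tag{22}$$
The trace norm of such a word is $\tilde O(\ell L^{|\mathbf v|-2})$.

### 5.2 Row S1

Take $j=1$ and substitute $E^TKE=\sigma_2-M^{-1}$. This gives $\Delta\operatorname{tr}K=\operatorname{tr}M(E^TXE-I)$. By (19),
$$\Delta\operatorname{tr}K=\alpha_b(\theta_a-1)+\alpha_a(\theta_b-1)+2X_{ab}+\tilde O\big(\beta(|\alpha_a|+|\alpha_b|+|X_{ab}|)+1/\ell\big).$$
By (20), (22) and (1), the error has mean $\tilde O(\Xi^2\zeta^2/L+1/\ell)=\tilde O(\eta)$. Lemma 4, (12) and (17) now give
$$\mathcal D\mu=\theta\mu\mp\gamma+\tilde O(\eta).$$
By definition, $\mathcal D\bar\mu=h\bar\mu\mp\gamma+O(1/\ell)$. Also $(\theta-h)\mu=O(\eta)$ by (9) and (1). Therefore
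$$\mathcal D(\mu-\bar\mu)=h(\mu-\bar\mu)+\tilde O(\eta).$$
Moreover $\|\Delta\operatorname{tr}K\|_2\lesssim\Xi^2\zeta$. So by (2),
$$\ell\,\mathbb E(\Delta(\mu-\bar\mu))^2\lesssim\frac{\Xi^4\zeta^2}\ell=\eta^2\,\frac{\Xi^4L^2}{\ell(1-h)}=O(\eta^2).$$
Since $\operatorname{rate}(\eta)\ge h$, (16) holds.

### 5.3 Rows S2, S3, M1 and M2

**Lemma 6.** *For $2\le j\le4$,*
$$\mathcal D\tau(\mathbf w)=(1-j)\tau(\mathbf w)+\sum_{i<k}\tau(A_i\cdots A_k)\,\tau(A_k\cdots A_jA_1\cdots A_i)+\tilde O(\Xi^2\zeta L^{j-2}+1_{j=4}),$$
*and $\ell\,\mathbb E(\Delta\tau(\mathbf w))^2\lesssim(\Xi^2\zeta L^{j-2})^2$.*

*Proof.* A single letter cut contributes $\mathbf v_{ab}+\mathbf v_{ba}+\tilde O((\beta_1+\beta_2)L^{j-1})$, where $|\mathbf v|=j+1$. By Lemma 4,
$$\mathbb E\mathbf v_{ab}=\operatorname{tr}((W-J)\mathbf v)/\ell^2\lesssim\zeta L^{j-2}.$$
So this term has mean $\tilde O(\Xi^2\zeta L^{j-2})$ and $L^2$ norm $\tilde O(\Xi^2\zeta L^{j-1})$.

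In every other term, replace each $M$ by $\sigma_2$, each short block by $0$, and each long block by $\operatorname{diag}(\mathbf v_{aa},\mathbf v_{bb})$. By (19)–(22), the error has $L^2$ norm $\tilde O(\Xi^2\zeta L^{j-2})$.

After this replacement, a term with $i$ letter cuts and $k$ gap cuts vanishes unless it has no short block and $i$ is even. In that case (21) forces $i+2k\le j$. Three kinds of term remain.

- Each of the $j$ single gap cuts contributes $-\mathbf v_{aa}-\mathbf v_{bb}$, where $\mathbf v$ is a rotation of $\mathbf w$.
- Each pair of letter cuts contributes $\mathbf v_{aa}\tilde{\mathbf v}_{bb}+\mathbf v_{bb}\tilde{\mathbf v}_{aa}$, where $\mathbf v,\tilde{\mathbf v}$ are the two subwords.
- If $j=4$, the terms with $i+2k=4$ are $\tilde O(1)$.

Now (12) and (17) give the drift.

By (22), each remaining term has second moment $\tilde O(L^{2j-4}\max_\pm\theta)$, and $\tau(\mathbf w)^2$ obeys the same bound. Since $\theta=O(\ell\zeta^2)$ and $L^2\le\ell$, the second claim follows from (17). ∎

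Lemma 6 gives
$$\mathcal D\theta=\theta^2-\theta+\tilde O(\Xi^2\zeta),\quad \mathcal D\rho=\rho^2-\rho+\tilde O(\Xi^2\zeta),\quad \mathcal D\kappa=(3\theta-2)\kappa+\tilde O(\Xi^2\zeta L).$$
The targets $h,\bar\rho,\bar\kappa$ solve these equations exactly when $\mathcal D$ is replaced by $-t\frac d{dt}$ and the errors are dropped. Subtracting and using $\Phi\le1$, we obtain the drift condition in (16) with
$$c=2h-1\ \ \text{(S2)},\qquad c=2\bar\rho-1\ \ \text{(M1)},\qquad c=3h-2\ \ \text{(S3)}.$$
By (3), the first two values are at most $\operatorname{rate}(\zeta)$, and the third is at most $\operatorname{rate}(\zeta L)$. The increments of the three targets are $O(h/\ell)$, $O(h/\ell)$ and $O(hL/\ell)$. So Lemma 6 and (2) also give the second-moment condition in (16).

For M2, Lemma 6 gives
$$\mathcal D\chi=(\theta_++\theta_-+2\rho-3)\chi+2\tau(K_+^2K_-)\,\tau(K_+K_-^2)+\tilde O(\Xi^2\zeta L^2+1).$$
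By Cauchy–Schwarz, $\tau(K_\pm^2K_\mp)^2\le\theta_\pm\chi$. Also $\theta_\pm\le1+O(1/R)$, $\rho\le O(1/R)$ and $L\le2/t$. Hence $\mathcal D\chi\le\chi+O(\bar Y/R)$. The envelope has rate at least $1$, so (15) holds.

### 5.4 Row S4

Put $\Lambda=R^4L$, $\varrho_i(x)=(|K|^i)_{xx}$ and $\hat\varrho_i=\varrho_i(a)+\varrho_i(b)$. A block of length $i$ has norm $O(\hat\varrho_i)$. The sequences $\hat\varrho_i$ and $\langle\varrho_i\rangle$ are moment sequences, so they are log-convex in $i$. From $\operatorname{tr}K^p\le\Lambda^p$ we get
$$\langle\varrho_{p-f}\rangle\le R^f\Lambda^{p-f}/\ell\quad(0\le f<p),\qquad \langle\varrho_{p+1}\rangle\le\Lambda^{p+1}/\ell.$$
Call a term *negligible* if its mean is $O(\Lambda^p/(R\ell))$. We go through the expansion of $\Delta\operatorname{tr}K^p$.

**One letter cut.** By (19), the term is
$$2(K^{p+1})_{ab}+O\big(\beta|(K^{p+1})_{ab}|+\beta_1\varrho_{p+1}(a)+\beta_2\varrho_{p+1}(b)\big).$$
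The trace norm and the Frobenius norm of $K^{p+1}$ are at most $\Lambda^{p+1}$. By Lemma 4 and (20), the mean is $\tilde O((\xi/L)\Lambda^{p+1}/\ell)$, so the term is negligible.

**One gap cut.** Up to a negligible error, these $p$ terms have total mean $-2p\operatorname{tr}K^p/\ell$.

**Two letter cuts and no gap cut.** The block lengths $i\le k$ satisfy $i+k=p+2$. Replacing $M$ by $\sigma_2$, and the blocks by principal submatrices, costs $O(R^{-2}\hat\varrho_2\hat\varrho_p)=O(\hat\varrho_p/R)$. This is negligible.

Each of the $p$ terms with $i=2$ becomes
$$\theta_a\varrho_p(b)+\theta_b\varrho_p(a)+2X_{ab}(K^p)_{ab}.$$
The last summand is negligible by Cauchy–Schwarz and (22). The first two have total mean at most $(2+O(1/R))\theta\operatorname{tr}K^p/\ell$.

For $i\ge3$, use $|(K^i)_{ab}|^2\le\varrho_i(a)\varrho_i(b)$. The term is $O(\varrho_i(a)\varrho_k(b)+\varrho_i(b)\varrho_k(a))$. Its mean is $O(\langle\varrho_3\rangle\langle\varrho_{p-1}\rangle)=O(LR\Lambda^{p-1}/\ell)$ by (8), so it is negligible.

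**All other terms.** If $r=0$, the term is $O(1)$. If $r+k=2$ and $r\ge1$, it contains a short block and is $O(R^{-2}\hat\varrho_p)$. If $r\ge1$ and $r+k=2+f$ with $f\ge1$, then (21) and log-convexity bound it by
$$O(\hat\varrho_2^{\,r-1}\hat\varrho_{p-f})=O(R^{f+1}\hat\varrho_{p-f}),$$
whose mean is $O(R^{1-2f}\Lambda^p/\ell)$. All these terms are negligible.

Altogether,
$$\mathcal D\operatorname{tr}K^p\le p(h-1)\operatorname{tr}K^p+O(\Lambda^p/R).$$
Since $\operatorname{rate}(L)\ge h-1$, this proves (15).

## 6. The diagonal rows

Let $K^\circ,X^\circ$ be $K,X$ with their diagonals set to zero. Rows S5 and S6 both follow from the next lemma.

**Lemma 7.** *Let $y\in\mathbb R^S$ satisfy $Q=\langle\varphi(y_x)\rangle\le N^{-\delta}$, and put $z_x=(K^\circ_{xa})^2y_b+(K^\circ_{xb})^2y_a$. Suppose that $|y'_x|\le|y_x+z_x+\nu_x|$ for $x\in S'$, and set $\nu_a=\nu_b=0$. Suppose also that there are numbers $\varsigma_x=O(1/R)$ such that, with $\varsigma^2=\langle\varsigma_x^2\rangle$,*
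$$\ell|\mathbb E\nu_x|\le\varsigma_x,\qquad \ell\,\mathbb E\nu_x^2\le\varsigma_x^2,\qquad \sum_x\mathbb E\nu_x^p=O(\varsigma^2+Q/R).$$
*Then*
$$\mathcal DQ\le\theta Q+2\langle\theta_xy_x\rangle\langle y_x\rangle+O(Q/R+\varsigma\sqrt Q+\varsigma^2).$$

*Proof.* The binomial theorem and Young's inequality give, for real $y,z,\nu$,
$$\varphi(y+z+\nu)\le\varphi(y)+\varphi'(y)\nu+2yz+\tfrac32\varphi(z)+C\big(|y^{p-1}z|+y^{p-2}\nu^2+\varphi(\nu)\big),$$
where $\varphi'$ is the derivative. Apply this at each $x\in S$, sum over $x$, and take expectations.

The terms containing $\nu$ contribute $O(Q/R+\varsigma\sqrt Q+\varsigma^2)$.

The terms $2y_xz_x$ contribute $4\mathbb Ef(a)y_b$, where $f(a)=\sum_x(K^\circ_{xa})^2y_x$. Here $\langle f\rangle=\langle(\theta_x-\alpha_x^2)y_x\rangle$ and $\langle f^2\rangle\le4R^2Q$. By (12), the contribution is $4\langle\theta_xy_x\rangle\langle y_x\rangle+O(Q/R)$.

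By (8) and (11), $K_{xa}^2+K_{xb}^2\le2/3$. Convexity then gives
$$\tfrac32\varphi(z_x)\le K_{xa}^2\varphi(y_b)+K_{xb}^2\varphi(y_a).$$
So these terms contribute at most $2\theta Q+O(Q/R)$.

The terms $|y_x^{p-1}z_x|$ contribute $O(RQ^{3/2})=O(Q/R)$.

Finally, remove the indices $a$ and $b$ from the sum. Since $z_a=K_{ab}^2y_a$ and $z_b=K_{ab}^2y_b$, this subtracts at least $\varphi(y_a)+\varphi(y_b)$, whose mean is $2Q+O(Q/R)$. Now apply (17). ∎

We next compute the new diagonal entries. Fix $x\in S'$, and put $f=P'e_x$ and $\mathbf z=ME^TKf$. By (4), $K(f+E\mathbf z)=K'f+E\sigma_2\mathbf z$, and the two summands on the right are orthogonal. Thus
$$\alpha_x'=f^TKf+f^TKE\mathbf z,\qquad \theta_x'=\|K(f+E\mathbf z)\|^2-\|\mathbf z\|^2.$$
Also $Kf=Ke_x+K(e_a+e_b)/(\ell-2)$. Let $v_1=(K_{xa},K_{xb})^T$ and $v_2=(X_{xa},X_{xb})^T$, and let $X_{[ab]}$ be the $\{a,b\}$ principal submatrix of $X$. Then
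$$\Delta\alpha_x=v_1^TMv_1+O(\|v_1\|/\ell+\ell^{-2}),\tag{23}$$
$$\Delta\theta_x=2v_2^TMv_1+v_1^TM(X_{[ab]}-I)Mv_1+O\big((\|v_2\|+R\|v_1\|)/\ell+R/\ell^2\big).\tag{24}$$

### Row S5

Take $y_x=R^3\alpha_x$. By (19) and (23), $y'_x=y_x+z_x+\nu_x$ with
$$R^{-3}\nu_x=2K^\circ_{xa}K^\circ_{xb}+O\big(\beta\|v_1\|^2+\|v_1\|/\ell+\ell^{-2}\big).$$
This formula also covers $\nu_a=\nu_b=0$. By (11), $\nu_x=O(1)$. So the $p$th-moment hypothesis of Lemma 7 follows from the second-moment hypothesis.

By (12), $\ell\,\mathbb EK^\circ_{xa}K^\circ_{xb}\lesssim\zeta/L$. Also $\ell\,\mathbb E(K_{xa}K_{xb})^2\le2\theta_x^2/\ell$. When one of $a,b$ is fixed, the root mean square of $\beta$ over the other is $O(\sqrt{R/\ell}+R^{-5}\sqrt Q)$. We may therefore take
$$\varsigma_x=\tilde O\big(\zeta/L+\sqrt{\theta_x/\ell}\big)+O(\sqrt Q/R).$$
By (9), $\varsigma=O(\bar Y^{1/2}/R)$. Also $\langle\theta_xy_x\rangle\langle y_x\rangle\lesssim\sqrt Q\,|\mu|\lesssim\bar Y/\Xi$. Lemma 7 gives $\mathcal DQ\le hQ+O(\bar Y/R)$. The envelope has rate at least $h$ by (3), so (15) holds.

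### Row S6

Take $y_x=(\theta_x-1)_+$. For $x\in S'$ put
$$\nu_x=\Delta\theta_x-K_{xa}^2(\theta_b-1)-K_{xb}^2(\theta_a-1).$$
Then $y_x'\le(y_x+z_x+\nu_x)_+$.

Let $\hat X_{xy}=|X_{xy}|+R|K_{xy}|$. Its entries are $O(R)$, and $\sum_y\hat X_{xy}^2\lesssim L^2$. By (19) and (24), for all $x\in S$,
$$\nu_x=2(X^\circ_{xa}K^\circ_{xb}+X^\circ_{xb}K^\circ_{xa})+O(\mathcal E+\mathcal E^*),$$
where
$$\mathcal E=\beta_1\hat X_{xa}|K_{xa}|+(\beta_1+\beta_2)\hat X_{xa}|K_{xb}|+|X_{ab}K_{xa}K_{xb}|+\hat X_{xa}/\ell+R/\ell^2,$$
and $\mathcal E^*$ is $\mathcal E$ with $a$ and $b$ exchanged.

By (12), the main term has mean $\tilde O(\zeta/\ell)$. By (2), (20), (22) and Cauchy–Schwarz, each term of $\mathcal E$ has mean $\tilde O(\xi/\ell)$; for the first term, average over $b$ first. Furthermore,
$$\nu_x^2\le CR^2\beta_1^2K_{xa}^2+\tilde O\big(\hat X_{xa}^2K_{xb}^2+\hat X_{xa}^2/\ell^2+\ell^{-4}\big)+(a\leftrightarrow b).\tag{25}$$
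Hence $\ell\,\mathbb E\nu_x^2\lesssim\xi^2$. We may take all $\varsigma_x$ equal to one value $\varsigma=\tilde O(\xi)$.

It remains to check the $p$th moment. Sum (25) over $x$ and use $\beta_1,\beta_2=O(R^{-2})$. For every fixed $a$,
$$\frac1\ell\sum_{b:\,(a,b)\text{ admissible}}\ \sum_x\nu_x^2=O(1/R)+\tilde O(L^2/\ell)=O(1/R),$$
and the same holds with $a$ and $b$ exchanged. Also (24) and $X_{xy}^2\le\theta_x\theta_y$ give $|\nu_x|\le C(1+y_x+y_a+y_b)$. Therefore
$$\sum_x\mathbb E\nu_x^p\le C\sum_x\mathbb E\big(1+y_x^{p-2}+y_a^{p-2}+y_b^{p-2}\big)\nu_x^2=O(\varsigma^2+Q/R).$$
So Lemma 7 applies.

At most a fraction $\theta$ of the stubs have $\theta_x>1$. By Cauchy–Schwarz, $\langle y_x\rangle^2\le\theta Q$. Since $\theta_xy_x=y_x+y_x^2$, this gives $\langle\theta_xy_x\rangle\langle y_x\rangle\le\theta Q+Q^{3/2}$. As $\bar Y=N^{\delta/2}\xi^2$, we conclude that
$$\mathcal DQ\le3hQ+O(\bar Y/R).$$
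The envelope has rate $3h$, so (15) holds.

All rows have now been checked. This proves Proposition 5 and completes the proof of Theorem 1. ∎

## References

- **[Ba]** H. Bass, The Ihara–Selberg zeta function of a tree lattice, *Internat. J. Math.* 3 (1992).
- **[CM]** G. Cohen and G. Maor, Quantitative results on super-Ramanujan graphs, ECCC TR26-163 (2026).
- **[ES]** P. Erdős and H. Sachs, Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl, *Wiss. Z. Univ. Halle* 12 (1963).
- **[HJ]** R. Horn and C. Johnson, *Matrix Analysis* and *Topics in Matrix Analysis*, Cambridge University Press.
- **[HMY]** J. Huang, T. McKenzie and H.-T. Yau, Ramanujan property and edge universality of random regular graphs, arXiv:2412.20263.
- **[LPS]** A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, *Combinatorica* 8 (1988).
- **[LS]** N. Linial and M. Simkin, A randomized construction of high girth regular graphs, arXiv:1911.09640.
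- **[Ma]** G. Margulis, Explicit group-theoretical constructions of combinatorial schemes and their application to the design of expanders and concentrators, *Probl. Inf. Transm.* 24 (1988).
- **[Mo]** M. Morgenstern, Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$, *J. Combin. Theory Ser. B* 62 (1994).
- **[MOP]** S. Mohanty, R. O'Donnell and P. Paredes, Explicit near-Ramanujan graphs of every degree, arXiv:1909.06988.
- **[MSS]** A. Marcus, D. Spielman and N. Srivastava, Interlacing families I: Bipartite Ramanujan graphs of all degrees, *Ann. of Math.* 182 (2015).
- **[OAI]** OpenAI, Deterministic nonbipartite Ramanujan graphs in every fixed degree, preprint, 23 September 2026, github.com/openai/math.
- **[Pa]** P. Paredes, Spectrum preserving short cycle removal on regular graphs, arXiv:2002.07211.
- **[Ra]** P. Raghavan, Probabilistic construction of deterministic algorithms: approximating packing integer programs, *J. Comput. System Sci.* 37 (1988).
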